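\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\t}{\tilde}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Two-way traffic with random passing times.\\
Fundamental diagram, shocks, and a counterexample\\
to the criterion for phase separation.}
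\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a lattice gas of oppositely charged particles driven in opposite
directions, in which each pair needs a random time to pass. For every
distribution of this time with $2+\delta$ moments we find the Fundamental
diagram and the Phase diagram in terms of the shape function of last passage
percolation. We also prove the hydrodynamic limit, for all times and through
shocks, to the unique entropy solution of a coupled system of two
conservation laws. No invariant measure has to be known and no artificial
viscosity is added. Finally, we show that the criterion for phase separation
conjectured by Kafri, Levine, Mukamel, Sch\"utz and T\"or\"ok fails in this
class: their coefficient $b$ can be arbitrarily large while the system stays
homogeneous at every density.
\end{abstract}

\noindent{\bf Keywords}: driven diffusive system, traffic flow, hydrodynamic
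limit, phase separation, last passage percolation.

\section{Introduction}\label{s:intro}

Particles kept out of equilibrium by an external field can organize themselves
on a line in ways that are impossible for a short range Gibbs state. The
standard models of this behavior are \emph{driven diffusive systems} (DDS),
lattice gases with biased jumps which go back to \cite{KLS} and also serve as
models of traffic. With one type of particles and monotone dynamics, the
macroscopic evolution can be derived even if the steady states are unknown
\cite{Se}. With two types of particles much less has been proven.

In the basic model with two types, each site of a one-dimensional lattice holds
a positive particle ($+$), a negative particle ($-$) or a vacancy ($\cdot$).
Positive particles jump to the right into vacancies, negative ones jump to the
left, and a pair $+-$ turns into $-+$, all after exponential waiting times
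\cite{AHR}. One may think of cars going both ways along a narrow road. The
steady state of this model is explicit \cite{RSS}, but the calculation does not
survive a change of the waiting time distribution. Blank \cite{Bl} treated the
opposite extreme, where free particles move synchronously and passing takes a
fixed time. He computed the average velocities outside a hysteresis region and
found a transition between free and jammed flow. This leaves three questions.

The first is how the velocities depend on the densities (the \emph{Fundamental
diagram}) for a general passing time, and whether the transition survives
randomness.

The second is whether the densities follow the expected system of conservation
laws. For models with product invariant measures this is known while the
solution is smooth \cite{TV}. Beyond shocks, Fritz and T\'oth \cite{FT} showed
for one such model, with a strong artificial stirring added, that all limit
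points are entropy solutions. For the exponential model the system was
identified and studied in \cite{CZ}.

The third is whether the particles separate at high density into a gas and a
macroscopic \emph{cluster}, that is, a segment without vacancies. Simulations
suggested so in \cite{AHR} and in the two-lane model of \cite{KSZ}, but in the
first case the exact solution showed them to be misleading \cite{RSS}. Kafri,
Levine, Mukamel, Sch\"utz and T\"or\"ok \cite{KLMST} therefore conjectured a
general criterion for density-conserving systems. Let $J_n$ be the stationary
current through a cluster of $n$ particles, regarded as an open system. If
\begin{equation}\label{e:crit}
 J_n=J_\infty\bigl(1+b/n+o(1/n)\bigr),\qquad J_\infty>0,
\end{equation}
then the system should separate at high densities exactly when $b>2$. The
prediction in \cite{KLMSW} of a separated phase with a non-vanishing current
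rests on this criterion.

Our aim is to answer these questions for the following model. Time takes the
values $t=0,\frac12,1,\dots$, and the moves at time $t$ are determined from the
positions at time $t-\frac12$.
\begin{enumerate}
\item At integer times each positive particle with a vacancy on its right
      \emph{hops} into it.
\item At half-integer times each negative particle with a vacancy on its left
      hops into it.
\item Two particles which first form a pair $+-$ at time $s$ \emph{exchange}
      their positions at time $s+\tau$.
\end{enumerate}
The passing times $\tau$ of different encounters are independent and
identically distributed positive integers. We assume only that
$\IE\tau^{2+\delta}<\infty$ for some $\delta>0$. For constant $\tau$ this is
the model of \cite{Bl} with one change: the conflict in a triple $+\cdot-$ is
settled by the alternation of the two signs, and not by a special long
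interaction. Here is an example.
\begin{center}
\begin{tabular}{ll@{\qquad}ll@{\qquad}ll}
\verb"++..-.-" & $t=0$   & \verb"+.+--.." & $t=3/2$ & \verb".+--+.." & $t=3$\\
\verb"++.-.-." & $t=1/2$ & \verb".+-+-.." & $t=2$   & \verb".+--+.." & $t=7/2$\\
\verb"+.+-.-." & $t=1$   & \verb".+-+-.." & $t=5/2$ & \verb".-+-.+." & $t=4$
\end{tabular}
\end{center}
The first encounter begins at $t=1$ and has $\tau=1$. Two more begin at $t=2$,
the left one with $\tau=2$ and the right one with $\tau=1$.

The distribution of $\tau$ enters our results through one function. Place
independent copies $\tau_z$ of $\tau$ at the points $z\in\IZ^2$. For $z\le z'$
(coordinatewise) let $G(z,z')$ be the largest sum of these numbers along a path
from $z$ to $z'$ with steps $e_1=(1,0)$ and $e_2=(0,1)$, both ends included.
The \emph{shape function} of last passage percolation is the almost sure limit
\[
 g(v):=\lim_{n\to\infty}n^{-1}G(0,\fl{nv}),\qquad v\in\IR_+^2 .
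\]
It is finite, continuous, concave and homogeneous of degree one \cite{Ma}. We
call $c=(c_1,c_2)$ a \emph{flat slope} if $g(v)=c\cdot v$ on a sector with
nonempty interior.

Denote by $\rho,\t\rho$ the densities of positive and negative particles, and
set
\[
 \nu:=1-\rho-\t\rho,\qquad
 \Delta:=\{(\rho,\t\rho):\ \rho>0,\ \t\rho>0,\ \nu\ge0\}.
\]
A configuration on $\IZ$ \emph{has densities} $(\rho,\t\rho)$ if these are the
limiting frequencies of the two signs on each of the two half-lines. We begin
with the qualitative result.

\begin{theorem}\label{t:phase}
\emph{(a)} Let the initial configuration have densities
$(\rho,\t\rho)\in\Delta$. Then almost surely all positive particles have an
average velocity $V$, and all negative particles have an average velocity
$-\t V$. The numbers $V,\t V>0$ depend only on $(\rho,\t\rho)$ and on the law
of $\tau$.

\emph{(b)} In the interior of $\Delta$ the pair $(V,\t V)$ fails to be
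differentiable exactly on the straight lines $c_1\rho-c_2\t\rho=\pm\nu$, where
$c$ runs over the flat slopes.

\emph{(c)} Let $\tau\le m$, and let $\IP(\tau=m)$ exceed the critical
probability of oriented site percolation on $\IZ^2$. Then there are such phase
transitions on the lines
\[
 (m+1)\rho=1+(m-1)\t\rho,\qquad (m+1)\t\rho=1+(m-1)\rho .
\]
\end{theorem}

The lines in (c) bound the jammed phases of \cite{Bl} for $\tau\equiv m$. Thus
the transition stays at the same place when a sufficiently small fraction of
the passing times is shortened at random.

To state the quantitative result, let $\Gamma$ be the boundary of the convex
set
\[
 \cK:=\{a\in\IR^2:\ a\cdot v\ge g(v)\ \text{ for all } v\in\IR^2_+\}.
\]

\begin{theorem}\label{t:fund}
For $(\rho,\t\rho)\in\Delta$ there are unique points $a,\t a\in\Gamma$ with
\begin{equation}\label{e:lines}
 a_1\rho-a_2\t\rho=\nu,\qquad \t a_1\rho-\t a_2\t\rho=-\nu ,
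\end{equation}
and the average velocities are
\begin{equation}\label{e:V}
 V=\frac{2+\t a_2-a_2}{a_2+\t a_2},\qquad
 \t V=\frac{2+a_1-\t a_1}{a_1+\t a_1}.
\end{equation}
\end{theorem}

For constant $\tau$ we have $\cK=[\tau,\infty)^2$, and (\ref{e:V}) gives the
formulas found in \cite{Bl} for the free and jammed phases.

Next we let the densities vary in space. The expected equations are
\begin{equation}\label{e:sys}
 \partial_t\rho+\partial_x(\rho V)=0,\qquad
 \partial_t\t\rho-\partial_x(\t\rho\t V)=0 .
\end{equation}
For $c\in\Gamma$ put
\[
 \ell_c^\pm:=(c_1\pm1)\rho-(c_2\mp1)\t\rho\mp1,\qquad
 f_c^\pm:=(c_1\pm1)\rho V+(c_2\mp1)\t\rho\t V-1 .
\]
By a \emph{solution} we mean a weak solution of the Cauchy problem for
(\ref{e:sys}) with values in $\Delta$ and with $\rho,\t\rho$ bounded away from
zero. It is an \emph{entropy solution} if, in the sense of distributions on
$t>0$,
\begin{equation}\label{e:ent}
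 \partial_t|\ell_c^\pm|+\partial_x\bigl(f_c^\pm\sgn\ell_c^\pm\bigr)\le0
 \qquad\text{for all }c\in\Gamma\text{ and both signs.}
\end{equation}
By (\ref{e:lines}) the level sets of $a$ and $\t a$ are straight lines. This is
the structure of a Temple system \cite{Te}, and (\ref{e:ent}) is the analogue
of Kruzhkov's inequalities for such systems.

\begin{theorem}\label{t:hydro}
Let $(\rho_0,\t\rho_0):\IR\to\Delta$ be measurable, with both components
bounded away from zero. Then \emph{(\ref{e:sys})} has exactly one entropy
solution $(\rho,\t\rho)$ with these initial data.

Consider a sequence of initial configurations indexed by $n$. Suppose that at
$t=0$, for all $x<x'$,
\[
 \frac1n\,\#\{\text{positive particles in }(nx,nx']\text{ at time }\fl{nt}\}
 \longrightarrow\int_x^{x'}\rho(s,t)\,ds ,
\]
and likewise for negative particles and $\t\rho$. Then almost surely the same
holds for all $t\ge0$.
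\end{theorem}

Here all the systems use one array of passing times, as explained in
Section~\ref{s:model}. The data may be large and need not have bounded
variation. We know of no earlier derivation of a coupled system beyond shocks
from a random lattice gas whose invariant measures are unknown.

The last result concerns the criterion (\ref{e:crit}). Fix an integer $K\ge1$
and $\sigma\in(0,1)$, and let
\begin{equation}\label{e:geo}
 \tau=1+K\xi,\qquad \IP(\xi=k)=(1-\sigma^2)\sigma^{2k},\quad k=0,1,\dots
\end{equation}
If each pair $+-$ carries a bounded counter, this is a Markov dynamics with
nearest neighbor moves, and it conserves both types of particles. Following
\cite{KLMST}, define $J_n$ as the long run number of exchanges per unit time
across a bond of an open chain of $n$ occupied sites. A positive particle is
always waiting just left of the chain and a negative one just right of it, and
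rule 3 applies to them too.

\begin{theorem}\label{t:crit}
Let $\tau$ be given by \emph{(\ref{e:geo})}.

\emph{(a)} $J_n\to J_\infty=1/g(1,1)>0$, and
\[
 \liminf_{n\to\infty}n\Bigl(\frac{J_n}{J_\infty}-1\Bigr)\ \ge\
 b_0:=\frac{K(1+\sigma)}{2+2(K-1)\sigma}.
\]

\emph{(b)} For all $0<\rho<1/2$ and $\ep>0$ there is $C$ with the following
property. Let $L$ be large, and start from any configuration with $\fl{\rho L}$
particles of each sign on a ring of $L$ sites. Call a time $t$ exceptional if,
in some arc of length at least $C\log L$, the density of one of the signs
differs from $\rho$ by more than $\ep$. Then almost surely the exceptional
times have upper frequency at most $1/L$.
\end{theorem}

In particular, in every stationary state the longest cluster has length
$O(\log L)$ with probability tending to one, however close the total density
$2\rho$ is to one. Yet $b_0=2.2$ for $K=6$, $\sigma=1/10$, and $b_0\to\infty$
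when $\sigma=1/K$ and $K\to\infty$. (The expansion (\ref{e:crit}) holds with
$b=3b_0/2$; see Remark~\ref{r:exact}.) So \emph{no threshold for $b$ can make
the criterion valid for all density-conserving systems}. We do not decide
whether the particular random-sequential models of \cite{KSZ,KLMSW} separate.

All proofs start from one observation. We delete the lengths of the particles,
as one does for hard rods \cite{BDS}, and record each exchange by the two
coordinates ``time minus position'' and ``time plus position''. Each coordinate
then satisfies the recursion of last passage percolation, with the same weights
but different boundary values. For one type of particles the link with growth
models and its use in hydrodynamics are due to Rost \cite{Ro} and
Sepp\"al\"ainen \cite{Se}. Several solutions of the recursion with common
exponential weights are studied in \cite{FS}. Our transfer of entropy
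inequalities between physical coordinates and particle labels follows the idea
of Wagner \cite{Wa}.

Section~\ref{s:model} fixes the notation, and Section~\ref{s:delay} contains
the reduction to last passage times. In Section~\ref{s:dual} we study the
functions (\ref{e:V}). Theorems~\ref{t:phase}--\ref{t:hydro} are proven in
Section~\ref{s:proofs}, and Theorem~\ref{t:crit} in Section~\ref{s:crit}.

\section{The model}\label{s:model}

We consider configurations on $\IZ$ in which each half-line contains infinitely
many particles of each sign. In Theorem~\ref{t:hydro} this is no restriction,
because influence spreads at a bounded speed and the $n$-th configuration may
be changed outside $[-n^2,n^2]$.

Particles of the same sign never change their order. Label the positive
particles by $i\in\IZ$, increasing to the left, so that those initially at
sites $\le0$ have $i\ge1$. Label the negative particles by $j\in\IZ$,
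increasing to the right, so that those initially at sites $\ge1$ have $j\ge1$.
Then every particle meets its opponents in the order of increasing labels. The
set of all future encounters is
\[
 \cD:=\{z=(i,j):\ i\text{ is initially to the left of }j\}.
\]
If $z\in\cD$ and $z'\ge z$ then $z'\in\cD$, and only finitely many points of
$\cD$ are $\le z$. The encounter $z$ uses the passing time $\tau_z$. We write
$T(z)$ for the time of the exchange and $X(z)$ for the bond where it happens.
Here the bond $x$ joins the sites $x$ and $x+1$. Once those of the exchanges
$z-e_1,z-e_2$ which belong to $\cD$ are over, only vacancies separate $i$ from
$j$. By induction all $T(z)$ are finite.

Let $Z_1(x,t)$ be the label of the first positive particle to the right of the
bond $x$ at time $t$, and $Z_2(x,t)$ the label of the first negative particle
to its left. Put $Z=(Z_1,Z_2)$. The increments of $-Z_1$ and $Z_2$ in $x$ count
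the particles of each sign, and the increments of $Z_1$ and $Z_2$ in $t$ count
their passages across the bond. Each component changes by at most one per site
and per half-step. Clearly
\begin{equation}\label{e:inv}
 Z(X(z),T(z))=z,\qquad z\in\cD .
\end{equation}
The function
\[
 Y(x,t):=x+Z_1(x,t)-Z_2(x,t)
\]
counts vacancies: $Y(x,t)-Y(x-1,t)$ is $1$ if the site $x$ is vacant and $0$
otherwise.

The \emph{reduced position} of a particle at the site $x$ is $Y(x,t)$. It grows
by one when a positive particle hops, drops by one when a negative particle
hops, and does not change otherwise. In particular, exchanges do not affect it.
Adjacent particles have equal reduced positions. Write $y_i(t),\t y_j(t)$ for
the reduced positions, and define the \emph{delays}
\[
 u_i(t):=\fl t-y_i(t),\qquad \t u_j(t):=\ce t+\t y_j(t).
\]
The delay of a particle grows by one each time it misses its turn to hop, and
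is otherwise constant. For $z=(i,j)\in\cD$ set
\[
 U(z):=u_i(T(z)),\qquad \t U(z):=\t u_j(T(z)).
\]
At the exchange $y_i=\t y_j=X(z)+i-j$. Hence
\begin{equation}\label{e:XT}
 T(z)=\frac{U(z)+\t U(z)}2,\qquad
 \Bigl|X(z)-\frac{\t U(z)-U(z)}2-(j-i)\Bigr|\le\frac12 .
\end{equation}

\section{Dynamics of delays and last passage times}\label{s:delay}

The two delays evolve separately.

\begin{lemma}\label{l:rec}
For $z=(i,j)\in\cD$,
\[
 U(z)=\tau_z+\max\{U(z-e_1),U(z-e_2)\},\qquad
 \t U(z)=\tau_z+\max\{\t U(z-e_1),\t U(z-e_2)\},
\]
with the following conventions. If $z-e_2\notin\cD$, read $u_i(0)$ for
$U(z-e_2)$ and $-\infty$ for $\t U(z-e_2)$. If $z-e_1\notin\cD$, read $-\infty$
for $U(z-e_1)$ and $\t u_j(0)$ for $\t U(z-e_1)$.
\end{lemma}
\begin{proof}
Let $s=T(z)-\tau_z$ be the time when $i$ and $j$ become adjacent. In $(s,T(z)]$
the particle $i$ misses exactly $\tau_z$ turns. So we must show that
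$u_i(s)=\max\{U(z-e_1),U(z-e_2)\}$.

Let $t_0=T(z-e_2)$ if $z-e_2\in\cD$, and $t_0=0$ otherwise. Then $s\ge t_0$ and
$u_i(s)\ge u_i(t_0)=U(z-e_2)$. If $z-e_1\in\cD$ then $s\ge T(z-e_1)$. Since
$y_i\le y_{i-1}$ at all times, we get
$u_i(s)\ge u_{i-1}(T(z-e_1))=U(z-e_1)$. This proves one inequality.

For the other, suppose that $i$ misses its turn at an integer time
$t\in(t_0,s]$. At time $t-\frac12$ no negative particle lies between $i$ and
$j$, and these two are not yet adjacent. So $i$ is blocked by $i-1$, which has
not yet passed $j$. Thus $z-e_1\in\cD$, $T(z-e_1)\ge t$, and
\[
 u_i(t)=u_{i-1}(t-\tfrac12)+1 .
\]
As $\tau_{z-e_1}\ge1$, the particle $i-1$ misses its turn at the time
$\fl{T(z-e_1)}\ge t$. Hence $u_i(t)\le U(z-e_1)$. Therefore either
$u_i(s)=u_i(t_0)$ or $u_i(s)\le U(z-e_1)$.

The proof for $\t U$ is the same, with half-integer times in place of integer
ones.
\end{proof}

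For a particle $p$ of either sign, let $z_p\in\cD$ be its first encounter and
$y_p$ its initial reduced position. If $p$ starts at the site $x$ then
$|z_p-Z(x,0)|_\infty\le1$.

\begin{corollary}\label{c:lpp}
For $z\in\cD$,
\[
 U(z)=\max_{p:\ z_p\le z}\bigl(G(z_p,z)-y_p\bigr),\qquad
 \t U(z)=\max_{p:\ z_p\le z}\bigl(G(z_p,z)+y_p\bigr).
\]
\end{corollary}
\begin{proof}
Iterating Lemma~\ref{l:rec} gives the first formula with the maximum over
positive $p$ only. Let $p$ be negative and $z_p=(i,j)$. Then
$U(z_p)\ge\tau_{z_p}+u_i(0)\ge\tau_{z_p}-y_p$, and the recursion gives
$U(z)\ge G(z_p,z)-y_p$. So negative particles may be included. The second
formula is symmetric.
\end{proof}

The next lemma recovers the configuration at a given time from $U$ and $\t U$.
Put $\one=(1,1)$.

\begin{lemma}\label{l:sand}
If $z=Z(x,t)\in\cD$, then $T(z)\le t<T(z+\one)$ and
\[
 U(z)\le\fl t-Y(x,t)\le U(z+\one),\qquad
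 \t U(z)\le\ce t+Y(x,t)\le\t U(z+\one).
\]
\end{lemma}
\begin{proof}
Let $z=(i,j)$. At time $t$ the particles $i$ and $j+1$ are to the right of the
bond $x$, while $i+1$ and $j$ are to its left. This gives the bounds on $t$,
and also $y_{i+1}(t)\le Y(x,t)\le y_i(t)$. Since delays do not decrease,
\[
 U(z)\le u_i(t)\le\fl t-Y(x,t)\le u_{i+1}(t)\le U(z+\one).
\]
The argument for $\t U$ is the same.
\end{proof}

We use the shape theorem of \cite{Ma}: under our moment assumption, almost
surely $G(0,v)=g(v)+o(|v|)$ as $|v|\to\infty$ in $\IZ^2_+$. We need it for
moving starting points.

\begin{lemma}\label{l:shape}
Almost surely the following holds for all sequences $z_n\le z_n'$ in $\IZ^2$
such that $z_n/n\to z$ and $z'_n/n\to z'$. We have
$\limsup n^{-1}G(z_n,z'_n)\le g(z'-z)$. If both coordinates of $z'-z$ are
positive, then $n^{-1}G(z_n,z'_n)\to g(z'-z)$.
\end{lemma}
\begin{proof}
Fix a rational $\ep>0$. Call $w\in\IZ^2$ good if
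$|G(w,w+v)-g(v)|\le\ep|v|+C$ for all $v\in\IZ^2_+$. For large $C$ this has
positive probability. By the ergodic theorem on $\IZ^2$, almost surely for
every square $Q$ with rational vertices the square $nQ$ contains a good point
for all large $n$. So for large $n$ there are good points
$w_n\le z_n\le w_n'$ within distance $\ep n$ of $z_n$. The weights are
positive, hence $G(z_n,z_n')\le G(w_n,z_n')$. If $z'-z$ has positive
coordinates and $\ep$ is small, then also $G(z_n,z_n')\ge G(w_n',z_n')$. Let
$n\to\infty$, then $\ep\to0$, and use the continuity of $g$.
\end{proof}

\section{Duality relations and calculation of average velocities}\label{s:dual}

In this Section $V$ and $\t V$ stand for the expressions (\ref{e:V}). We first
parameterize the curve $\Gamma$ dual to $g$. The function
\[
 H(\kappa):=\max_{v\ge0,\ v_1+v_2=1}\bigl(g(v)-\kappa(v_2-v_1)\bigr),
 \qquad\kappa\in\IR,
\]
is convex and $1$-Lipschitz. A point $c$ belongs to $\cK$ if and only if
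$c_1+c_2\ge2H\bigl((c_2-c_1)/2\bigr)$. Therefore $\Gamma$ consists of the points
\[
 c(\kappa):=(H(\kappa)-\kappa,\ H(\kappa)+\kappa),\qquad\kappa\in\IR .
\]
The first coordinate does not increase with $\kappa$, and the second does not
decrease. Both are at least $1$, since $g(e_1)=g(e_2)=\IE\tau\ge1$.

\begin{lemma}\label{l:points}
Let $(\rho,\t\rho)\in\Delta$. The function
$\kappa\mapsto c_1(\kappa)\rho-c_2(\kappa)\t\rho$ decreases strictly from
$+\infty$ to $-\infty$. The points $a,\t a\in\Gamma$ in \emph{(\ref{e:lines})}
exist, are unique and depend continuously on $(\rho,\t\rho)$. Moreover
$V,\t V>0$.
\end{lemma}
\begin{proof}
When $\kappa$ grows by $h$, the decrease of $c_1$ and the increase of $c_2$ add
up to $2h$. So the function drops by at least $2h\min\{\rho,\t\rho\}$. This
gives existence, uniqueness and continuity. Since $\nu\ge-\nu$, the parameter
of $a$ does not exceed that of $\t a$. Thus $a_1\ge\t a_1$ and $a_2\le\t a_2$,
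and the numerators in (\ref{e:V}) are at least $2$.
\end{proof}

Introduce the matrices
\[
 \mathsf M(a,\t a):=\begin{pmatrix}a_1+1&a_2-1\\ \t a_1-1&\t a_2+1\end{pmatrix},
 \quad
 \mathsf D(\rho,\t\rho):=\begin{pmatrix}-\rho&\rho V\\ \t\rho&\t\rho\t V\end{pmatrix},
 \quad
 \mathsf S:=\begin{pmatrix}-1&1\\1&1\end{pmatrix}.
\]
The equations (\ref{e:lines}) say precisely that
$\mathsf M\,(-\rho,\t\rho)^{\top}=(-1,1)^{\top}$. Multiplying by the adjugate
of $\mathsf M$ we get
\begin{equation}\label{e:det}
 \rho\det\mathsf M=a_2+\t a_2,\qquad \t\rho\det\mathsf M=a_1+\t a_1 .
\end{equation}

\begin{lemma}\label{l:matrix}
On $\Delta$ we have $\mathsf M\mathsf D=\mathsf S$ and
$V+\t V=2/\bigl(\t\rho\,(a_2+\t a_2)\bigr)$.
\end{lemma}
\begin{proof}
The first columns agree by (\ref{e:lines}). By (\ref{e:det}) the matrix
$\mathsf M$ is invertible, and
\[
 \mathsf M^{-1}\binom11=\frac1{\det\mathsf M}
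 \binom{2+\t a_2-a_2}{2+a_1-\t a_1}=\binom{\rho V}{\t\rho\t V}.
\]
Taking determinants gives $\rho\t\rho\,(V+\t V)\det\mathsf M=2$. Now use
(\ref{e:det}) again.
\end{proof}

\begin{lemma}\label{l:kink}
The pair $(V,\t V)$ is differentiable at an interior point of $\Delta$ if and
only if neither $a$ nor $\t a$ is a flat slope.
\end{lemma}
\begin{proof}
A point $c$ of the line $c_1\rho-c_2\t\rho=\nu$ belongs to $\cK$ if and only if
$\nu v_1+c_2(\t\rho v_1+\rho v_2)\ge\rho g(v)$ for all $v\ge0$. Hence
\begin{equation}\label{e:max}
 a_2=\max_v\frac{\rho g(v)-\nu v_1}{\t\rho v_1+\rho v_2},\qquad
 \t a_2=\max_v\frac{\rho g(v)+\nu v_1}{\t\rho v_1+\rho v_2},
\end{equation}
where $v\ge0$ and $v_1+v_2=1$. The first maximum is attained at those $v$ for
which $g(v)=a\cdot v$. By concavity there is more than one such $v$ exactly when
$a$ is a flat slope. The same applies to $\t a$.

If both maximizers are unique, then $a_2$ and $\t a_2$ are differentiable by
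the envelope theorem. So are $a_1,\t a_1$ by (\ref{e:lines}), and so are
$V,\t V$.

Otherwise, vary the densities keeping $\rho/\t\rho$ fixed. Both expressions in
(\ref{e:max}) are then maxima of affine functions of $\nu/\rho$, and different
$v$ give different slopes. Thus $a_2$ and $\t a_2$ are convex in $\nu/\rho$,
and at least one has a corner. Then their sum has a corner, and by
Lemma~\ref{l:matrix} so does $V+\t V$.
\end{proof}

\begin{remark}\label{r:geo}
Let $\tau$ have the law (\ref{e:geo}), with mean $\mu$ and standard deviation
$s$. Then $g(v)=\mu(v_1+v_2)+2s\sqrt{v_1v_2}$ (see \cite{Jo}), and $\Gamma$ is a
branch of the hyperbola $(c_1-\mu)(c_2-\mu)=s^2$. Formula (\ref{e:V}) becomes
\[
 V=\frac{4\t\rho+2\nu+R_--R_+}{2\mu(\rho+\t\rho)+R_-+R_+},\qquad
 R_\pm=\sqrt{(\mu(\rho-\t\rho)\mp\nu)^2+4s^2\rho\t\rho}\,.
\]
This is analytic in $\Delta$. So rare lengthening of the passing times in the
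manner of (\ref{e:geo}) removes the transition, whereas rare shortening, by
Theorem~\ref{t:phase}(c), does not.
\end{remark}

\section{Proof of Theorems~\ref{t:phase}, \ref{t:fund} and \ref{t:hydro}}
\label{s:proofs}

We prove Theorem~\ref{t:hydro} through three lemmas and then deduce the other
two theorems. Define
\[
 \gamma(s):=\Bigl(-\int_0^s\rho_0,\ \int_0^s\t\rho_0\Bigr),\qquad
 Y_0(s):=s+\gamma_1(s)-\gamma_2(s),
\]
\[
 \Omega:=\{z\in\IR^2:\ z\ge\gamma(s)\text{ for some }s\},\qquad
 \Pi:=\IR\times[0,\infty).
\]
The set $\Omega$ is the closed region above the strictly decreasing curve
$\gamma$. On it we consider the macroscopic form of Corollary~\ref{c:lpp}:
\begin{equation}\label{e:HL}
 \cU(z):=\max_{s:\ \gamma(s)\le z}\bigl(g(z-\gamma(s))-Y_0(s)\bigr),\qquad
 \t\cU(z):=\max_{s:\ \gamma(s)\le z}\bigl(g(z-\gamma(s))+Y_0(s)\bigr).
\end{equation}
In accordance with (\ref{e:XT}), put
\begin{equation}\label{e:Phi}
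 \Phi(z):=\Bigl(\frac{\t\cU(z)-\cU(z)}2+z_2-z_1,\
                \frac{\cU(z)+\t\cU(z)}2\Bigr).
\end{equation}
Then $\Phi(\gamma(s))=(s,0)$, and $\Phi$ maps the interior of $\Omega$ into the
interior of $\Pi$.

We shall twice use the following fact. \emph{A bi-Lipschitz map from one of the
sets $\Omega,\Pi$ into the other, which sends the boundary onto the boundary
and the interior into the interior, is onto.} Indeed, the image of the interior
is open by invariance of domain. It is also relatively closed in the connected
interior of the target.

\begin{lemma}\label{l:lip}
The functions $\cU,\t\cU$ are Lipschitz, and their gradients belong to $\Gamma$
almost everywhere.
\end{lemma}
\begin{proof}
Let $z,z'\in\Omega$, and let $s$ attain the maximum for $\cU(z)$. Write
$z=\gamma(s)+\lambda v$ with $\lambda\ge0$, $v\ge0$, $v_1+v_2=1$. The ray from
$z'$ in the direction $-v$ leaves $\Omega$, so $z'=\gamma(s')+\lambda'v$ for
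some $s'$ and $\lambda'\ge0$. Since $\rho_0,\t\rho_0$ are bounded below,
\[
 |\det(v,\ z-z')|=|\det(v,\ \gamma(s)-\gamma(s'))|\ge{\rm const}\,|s-s'| .
\]
Therefore $|s-s'|+|\lambda-\lambda'|\le C|z-z'|$, and
\[
 \cU(z)-\cU(z')\le(\lambda-\lambda')g(v)+|s-s'|\le C'|z-z'| .
\]
Now let $z$ be an interior point where $\cU$ is differentiable. The function
$g$ is superadditive, so $\cU(z+v')\ge\cU(z)+g(v')$ for all $v'\ge0$. Hence
$\nabla\cU(z)\in\cK$. Also $\lambda>0$, and $\cU(z-hv)\ge\cU(z)-hg(v)$ for
$0<h<\lambda$. So $\nabla\cU(z)\cdot v\le g(v)$, which puts the gradient on the
boundary of $\cK$. The same proof works for $\t\cU$.
\end{proof}

The index $n$ will refer to the $n$-th system of Theorem~\ref{t:hydro}.

\begin{lemma}\label{l:conv}
The map $\Phi$ is a bi-Lipschitz bijection from $\Omega$ onto $\Pi$. Almost
surely $n^{-1}Z^n(\fl{nx},\fl{nt})$ converges locally uniformly to
$\bar Z:=\Phi^{-1}$. The functions $\rho=-\partial_x\bar Z_1$,
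$\t\rho=\partial_x\bar Z_2$ form a solution of \emph{(\ref{e:sys})} with the
data $(\rho_0,\t\rho_0)$.
\end{lemma}
\begin{proof}
We work on the event of Lemma~\ref{l:shape}. By assumption
$n^{-1}Z^n(\fl{ns},0)\to\gamma(s)$, and by the Lipschitz bound this is locally
uniform. Let $z$ be an interior point of $\Omega$. Then $\fl{nz}\in\cD^n$ for
large $n$. We claim that
\begin{equation}\label{e:Ulim}
 n^{-1}U^n(\fl{nz})\to\cU(z),\qquad n^{-1}\t U^n(\fl{nz})\to\t\cU(z).
\end{equation}
Let the maximizing particle in Corollary~\ref{c:lpp} start at $ns_n$. The
sequence $s_n$ is bounded, and its limit points $s$ satisfy $\gamma(s)\le z$.
So Lemma~\ref{l:shape} gives the upper bounds. For the lower bounds take $s$
with $\gamma(s)<z$ in both coordinates, and use a particle starting at
$ns+o(n)$. Such $s$ are dense in the interval $\{s:\gamma(s)\le z\}$, and $g$
is continuous. This proves (\ref{e:Ulim}).

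By the Arzel\`a--Ascoli theorem, every subsequence of the rescaled functions
$Z^n$ has a locally uniform limit point $\bar Z$, which is Lipschitz on $\Pi$.
By (\ref{e:inv}), (\ref{e:XT}) and (\ref{e:Ulim}) we have $\bar Z(\Phi(z))=z$
in the interior of $\Omega$, and by continuity on all of $\Omega$. Together
with Lemma~\ref{l:lip} this shows that $\Phi$ is bi-Lipschitz, hence onto
$\Pi$. So $\bar Z=\Phi^{-1}$, and the whole sequence converges.

Put $\bar Y=x+\bar Z_1-\bar Z_2$. By (\ref{e:Phi}),
\begin{equation}\label{e:comp}
 \cU\circ\bar Z=t-\bar Y,\qquad \t\cU\circ\bar Z=t+\bar Y .
\end{equation}
Bi-Lipschitz maps preserve null sets, so we may differentiate this almost
everywhere. Let $a,\t a\in\Gamma$ be the gradients of $\cU,\t\cU$ at
$\bar Z(x,t)$. The result is
\begin{equation}\label{e:chain}
 \mathsf M(a,\t a)\,\frac{\partial(\bar Z_1,\bar Z_2)}{\partial(x,t)}
 =\mathsf S .
\end{equation}
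The first column of (\ref{e:chain}) is (\ref{e:lines}). Since $a,\t a$ are
bounded, (\ref{e:det}) shows that the nonnegative functions $\rho,\t\rho$ are
bounded away from zero. Their sum is at most one by exclusion. So $a,\t a$ are
the points of Lemma~\ref{l:points}. By Lemma~\ref{l:matrix} the Jacobian matrix
of $\bar Z$ equals $\mathsf D(\rho,\t\rho)$. The equality of mixed derivatives
is now (\ref{e:sys}), and $\bar Z(\cdot,0)=\gamma$ gives the initial condition.
\end{proof}

\begin{lemma}\label{l:uniq}
A solution of \emph{(\ref{e:sys})} with the data $(\rho_0,\t\rho_0)$ satisfies
\emph{(\ref{e:ent})} if and only if it is the solution of
Lemma~\ref{l:conv}.
\end{lemma}
\begin{proof}
\emph{Step 1: passing to labels.} Take any solution. There is a Lipschitz map
$\bar Z$ on $\Pi$ with Jacobian matrix $\mathsf D(\rho,\t\rho)$ and
$\bar Z(\cdot,0)=\gamma$. By Lemma~\ref{l:points} all entries of this matrix
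are bounded away from zero. Consider two points of $\Pi$. If the increments of
$x$ and $t$ between them have the same sign, then $\bar Z_2$ changes by at
least a constant times their distance. If the signs are opposite, then
$\bar Z_1$ does. So $\bar Z$ is bi-Lipschitz. Also $\bar Z(x,t)>\gamma(x)$ for
$t>0$, so $\bar Z$ maps $\Pi$ onto $\Omega$.

With $\bar Y=x+\bar Z_1-\bar Z_2$, define Lipschitz functions $\cF,\t\cF$ on
$\Omega$ by
\[
 \cF\circ\bar Z=t-\bar Y,\qquad \t\cF\circ\bar Z=t+\bar Y .
\]
On $\gamma$ they equal $-Y_0$ and $Y_0$. Their gradients satisfy
(\ref{e:chain}). As $\mathsf D$ is invertible, Lemma~\ref{l:matrix} shows that
these gradients are the points $a,\t a\in\Gamma$ of (\ref{e:lines}). By
(\ref{e:Phi}), $\bar Z=\Phi^{-1}$ if and only if $\cF=\cU$ and $\t\cF=\t\cU$.
We show that $\cF=\cU$ is equivalent to (\ref{e:ent}) with the upper sign. The
same argument relates $\t\cF=\t\cU$ to the lower sign.

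\emph{Step 2: a scalar conservation law.} Use the coordinates $w=z_2-z_1$,
$r=z_1+z_2$ on $\Omega$, and put $\kappa=\partial_w\cF$. The inclusion
$\nabla\cF\in\Gamma$ means that $\nabla\cF=c(\kappa)$, that is,
$\partial_r\cF=H(\kappa)$. Hence
\begin{equation}\label{e:scalar}
 \partial_r\kappa-\partial_wH(\kappa)=0 .
\end{equation}
Fix $c=c(\kappa')\in\Gamma$ and let $\psi(z)=\cF(z)-c\cdot z$. Through $\bar Z$
we also regard $\psi$ as a function of $(x,t)$. Then
\[
 \psi_x=\ell_c^+,\quad \psi_t=-f_c^+,\qquad
 \psi_w=\kappa-\kappa',\quad \psi_r=H(\kappa)-H(\kappa').
\]
Moreover $\psi_x=-\rho(a_1-c_1)+\t\rho(a_2-c_2)$, so $\sgn\psi_x=\sgn\psi_w$ by
Lemma~\ref{l:points}. The Jacobian of $(w,r)$ with respect to $(x,t)$ is
$2\rho\t\rho(V+\t V)>0$. So for every Lipschitz test function $\varphi$ with
compact support in the interior,
\[
 \iint\sgn(\psi_x)\,(\psi_x\varphi_t-\psi_t\varphi_x)\,dx\,dt
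 =\iint\sgn(\psi_w)\,(\psi_w\varphi_r-\psi_r\varphi_w)\,dw\,dr .
\]
Nonnegativity of the left side for all $\varphi\ge0$ is (\ref{e:ent}).
Nonnegativity of the right side is Kruzhkov's inequality for (\ref{e:scalar})
with the constant $\kappa'$. Thus (\ref{e:ent}) with the upper sign holds if
and only if $\kappa$ is an entropy solution of (\ref{e:scalar}) in the interior
of $\Omega$.

\emph{Step 3: the Hopf--Lax formula.} We use two classical facts about a scalar
law with a Lipschitz flux. A bounded entropy solution is determined in a
triangle of dependence by its values on the base \cite{Kr}. The entropy
solution of the Cauchy problem is the space derivative of the viscosity
solution of the corresponding Hamilton--Jacobi equation \cite{KR}. Our $H$ is
convex and $g(v)=\inf_\kappa c(\kappa)\cdot v$, so the viscosity solution is
given by the Hopf--Lax formula with the kernel $g$. It follows that $\kappa$ is
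an entropy solution if and only if
\begin{equation}\label{e:local}
 \cF(z)=\max_{v\ge0,\ v_1+v_2=h}\bigl(\cF(z-v)+g(v)\bigr)
\end{equation}
whenever the triangle $\{z-v:\ v\ge0,\ v_1+v_2\le h\}$ lies in the interior of
$\Omega$. (One applies uniqueness to bases at Lebesgue points of
$r\mapsto\kappa(\cdot,r)$ and extends (\ref{e:local}) by continuity.)

The function $\cU$ satisfies (\ref{e:local}): one inequality is
superadditivity, and for the other we take $z-v$ on the segment joining $z$ to
the maximizing point $\gamma(s)$.

Conversely, let $\cF$ satisfy (\ref{e:local}). Integrating $\nabla\cF\in\cK$
along segments gives $\cF\ge\cU$. Starting from an interior point $z^0$, apply
(\ref{e:local}) repeatedly, each time with $h$ equal to half of the supremum of
its allowed values. We get points $z^0\ge z^1\ge\dots$ of $\Omega$ with
$\cF(z^k)=\cF(z^{k+1})+g(z^k-z^{k+1})$. They converge, and since the steps tend
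to zero the limit is a boundary point $\gamma(s)$. By superadditivity,
\[
 \cF(z^0)\le-Y_0(s)+g(z^0-\gamma(s))\le\cU(z^0). \qedhere
\]
\end{proof}

Lemmas~\ref{l:conv} and \ref{l:uniq} prove Theorem~\ref{t:hydro}.

\medskip

Now let a configuration have densities $(\rho,\t\rho)\in\Delta$, and use it for
every $n$. The constant $(\rho,\t\rho)$ is an entropy solution. So the rescaled
functions $Z$ converge almost surely to
\[
 \bar Z(x,t)=\bigl(\rho\,(Vt-x),\ \t\rho\,(\t Vt+x)\bigr),
\]
with $V,\t V$ given by (\ref{e:V}). The position $x_i(t)$ of the positive
particle $i$ satisfies $|x_i(t)-x_i(0)|\le2t$ and $Z_1(x_i(t)-1,t)=i$. Dividing
by $t$ we obtain $x_i(t)/t\to V$. In the same way each negative particle has
the velocity $-\t V$. With Lemma~\ref{l:points} this proves
Theorem~\ref{t:fund} and Theorem~\ref{t:phase}(a).

Every flat slope lies on $\Gamma$, because $g$ is concave. So claim (b) follows
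from Lemma~\ref{l:kink} and (\ref{e:lines}).

Claim (c) uses the flat edge of Durrett and Liggett \cite{DL}. We have
$g(v)\le m(v_1+v_2)$. The points with $\tau_z=m$ form a supercritical oriented
percolation, whose infinite clusters fill a cone with nonempty interior
\cite{Du}. In this cone $g(v)=m(v_1+v_2)$. Thus $(m,m)$ is a flat slope, and
$m(\rho-\t\rho)=\pm\nu$ are the stated lines. \qed

\section{Currents through clusters and absence of phase separation}
\label{s:crit}

In this Section $\tau_z=1+K\xi_z$ has the law (\ref{e:geo}). Both parts of
Theorem~\ref{t:crit} come from the recursion on a cylinder.

Fix $N$. Let the weights $\xi_z$ be periodic under $z\mapsto z+(N,-N)$ and
otherwise independent. The \emph{level} of $z=(i,j)$ is $r(z)=i+j$. Each level
has $N$ points up to the period. Consider an integer valued function $W$ on the
levels $r\ge r_0$ such that
\begin{equation}\label{e:W}
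 W(z)=\xi_z+\max\{W(z-e_1),W(z-e_2)\}\quad(r(z)>r_0),\qquad
 W(z+(N,-N))=W(z)+d .
\end{equation}
We call $d$ the \emph{twist}. The increments $A_z=W(z)-W(z-e_1)$ and
$B_z=W(z)-W(z-e_2)$ satisfy
\begin{equation}\label{e:AB}
 A_z=\xi_z+(A_{z-e_2}-B_{z-e_1})^+,\qquad
 B_z=\xi_z+(B_{z-e_1}-A_{z-e_2})^+ .
\end{equation}
So the increments on successive levels form a Markov chain on $\IZ_+^{2N}$,
which conserves $\sum(A_z-B_z)=d$. For $\sigma^2<\alpha<1$ let $\pi_\alpha$ be
the product law under which $\IP(A_z=k)$ is proportional to $\alpha^k$ and
$\IP(B_z=k)$ is proportional to $(\sigma^2/\alpha)^k$. The following lemma is
the periodic form of the well-known Burke property (see e.g. \cite{BCS}).

\begin{lemma}\label{l:burke}
The law $\pi_\alpha$ is stationary. In the stationary chain the $2N$ increments
along one period of any periodic path with steps $-e_1,e_2$ are independent and
have the same geometric laws. For each $d\in\IZ$ the chain with twist $d$ is
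irreducible, and its stationary law is $\pi_\alpha$ conditioned on the twist.
\end{lemma}
\begin{proof}
The weight $\alpha^A(\sigma^2/\alpha)^B$ equals $\sigma^{2\min\{A,B\}}$ times a
function of $A-B$. So $\min\{A,B\}$ is distributed as $\xi$ and is independent
of $A-B$. The update (\ref{e:AB}) keeps the difference and replaces the minimum
by $\xi_z$. Hence moving one corner of a periodic path upwards preserves the
product law. Any periodic path lying above a zigzag between two neighboring
levels is obtained from it by such moves. This proves the first two claims.

With suitable weights, $W$ takes on the next level any prescribed values of
twist $d$, up to a large additive constant. This fixes the differences
$A_z-B_z$ one level later, and the weights on that level fix the minima. So the
chain is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}(a)]
In the open chain there are no vacancies, and the exchange $(i,j)$ takes place
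at the bond $j-i\in\{0,\dots,n\}$. A pair becomes adjacent as soon as the
preceding exchanges are over. So
\[
 T(z)=\tau_z+\max\{T(z-e_1),T(z-e_2)\},
\]
where points outside the strip $0\le j-i\le n$ are omitted. Thus
$J_n=1/\lambda_n$, where $\lambda_n$ is the growth rate of last passage times in
the strip per step $\one$. It exists by the superadditive ergodic theorem.
Placing squares of side $k=\fl{n/2}$ along the strip, we see that
$\IE G(0,k\one)/(k+1)\le\lambda_n\le g(1,1)$. Hence, by Remark~\ref{r:geo},
\[
 \lambda_n\to\lambda_\infty:=g(1,1)=2+\frac{2K\sigma}{1-\sigma}.
\]

The strip embeds in the cylinder with $N=\ce{(n+1)/2}$. For a solution of
(\ref{e:W}) with $d=0$, the sum of $W$ over one period of a level grows from
each level to the next by $S=\sum A_z$. Therefore
\[
 \lambda_n\le2+2K\,\IE S/N ,
\]
where the mean is taken in the stationary law with $d=0$. By
Lemma~\ref{l:burke}, $\IP(S=k)$ is proportional to
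$\binom{k+N-1}{k}^2\sigma^{2k}$. Put $Q(\theta)=1-2\sigma\cos\theta+\sigma^2$.
By Parseval's identity the sum of these weights is
\[
 I_N:=\frac1{2\pi}\int_{-\pi}^{\pi}Q(\theta)^{-N}d\theta .
\]
Since $\sigma\,\partial_\sigma Q=Q-(1-\sigma^2)$, we have
\[
 \frac{2\,\IE S}N=\frac{\sigma\,\partial_\sigma\log I_N}{N}
 =(1-\sigma^2)\frac{I_{N+1}}{I_N}-1 .
\]
Laplace's method gives
$I_N=C_1(1-\sigma)^{-2N}N^{-1/2}\bigl(1+C_2/N+O(N^{-2})\bigr)$. So
\[
 \frac{2\,\IE S}N=\frac{2\sigma}{1-\sigma}
   -\frac{1+\sigma}{1-\sigma}\cdot\frac1{2N}+O(N^{-2}).
\]
Consequently
\[
 \lambda_n\le\lambda_\infty-\frac{K(1+\sigma)}{(1-\sigma)\,n}+O(n^{-2})
 =\lambda_\infty\Bigl(1-\frac{b_0}n\Bigr)+O(n^{-2}). \qedhere
\]
\end{proof}

\begin{remark}\label{r:exact}
For $\nu=0$ Theorem~\ref{t:fund} gives the current $1/(a_1+a_2)\le1/g(1,1)$.
So our open chain is in the maximal current phase, which is the setting of
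\cite{KLMSW}. Feeding it faster only increases $J_n$ and leaves $J_\infty$
unchanged. For $K=1$ the chain is the open exclusion process with parallel
update, solved in \cite{ERS,GN}. That solution gives
\[
 \lambda_n=\lambda_\infty-\frac{3(1+\sigma)}{2(1-\sigma)\,n}+O(n^{-2}).
\]
Since $\lambda_n-2$ is proportional to $K$, the expansion (\ref{e:crit}) holds
for every $K$, with $b=3b_0/2$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:crit}(b)]
Put $N=\fl{\rho L}$, and let $M=L-2N$ be the number of vacancies. Unroll the
ring onto $\IZ$. The weights become periodic as above, and the pathwise
Lemmas~\ref{l:rec} and \ref{l:sand} apply. The set $\cD$ contains all levels
from some $r_0$ on. A shift by one period to the left gives
\[
 U(z+(N,-N))=U(z)+M,\qquad \t U(z+(N,-N))=\t U(z)-M .
\]

\emph{Step 1: reduction to an integer twist.} The function $U'=(U-r)/K$
satisfies (\ref{e:W}) with the real twist $M/K$. Let $d=\fl{M/K}$ and
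$\theta=M/K-d$. On the level $r_0$ put $W=\fl{U'-\theta i/N}$ and
$W'=W+\theta i/N$, and extend both by the recursion. Then $W$ is integer valued
with twist $d$, and $0\le U'-W'\le1$ everywhere.

The value of $W'-W$ at $z$ lies between its values at $z-e_1$ and $z-e_2$. By
induction on the level, $W'-W$ does not decrease in $i$ and does not increase
in $j$. It gains $\theta<1$ per period. Hence, for $r(z)\ge r_0+2N$ and
$|v|_\infty\le N$,
\begin{equation}\label{e:UW}
 \bigl|U(z+v)-U(z)-(v_1+v_2)-K\bigl(W(z+v)-W(z)\bigr)\bigr|\le2K .
\end{equation}
Exchanging the two coordinates gives a function $\t W$ of twist $-d$ which is
related to $\t U$ in the same way.

\emph{Step 2: most levels are regular.} Choose $\alpha$ so that
$N(\IE A-\IE B)=d$ under $\pi_\alpha$. As $L\to\infty$ this $\alpha$ converges
to a point of $(\sigma,1)$. By the local limit theorem the twist equals $d$
with $\pi_\alpha$-probability at least ${\rm const}/\sqrt N$. Put
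$c_1=1+K\,\IE A$ and $c_2=1+K\,\IE B$. Then
\begin{equation}\label{e:c12}
 c_1-c_2+2=Kd/N+2\to1/\rho .
\end{equation}
Fix $\ep_1>0$ and let $\Lambda=C_0\log L$. Call $z$ \emph{regular} if both $U$
and $\t U$ grow by at most $\Lambda$ from $z$ to $z+\one$, and if for all
$0\le k,l\le N$
\begin{align*}
 |U(z+(-k,l))-U(z)+c_1k-c_2l|&\le\ep_1(k+l)+\Lambda,\\
 |\t U(z+(-k,l))-\t U(z)+c_2k-c_1l|&\le\ep_1(k+l)+\Lambda .
\end{align*}
By (\ref{e:UW}) these conditions follow from similar bounds on sums of
increments of $W$ and $\t W$. In the chain started from $\pi_\alpha$,
Lemma~\ref{l:burke} and Chernoff's inequality show that the bounds for $W$ fail
with probability at most $L^{-20}$, if $C_0$ is large. After conditioning on the
twist this probability is at most $L^{-19}$. The same holds for $\t W$.

Call a level \emph{bad} if it contains a point which is not regular. By the
ergodic theorem for the two irreducible chains, almost surely the bad levels
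have upper frequency at most $2NL^{-19}\le L^{-18}$.

\emph{Step 3: from levels to times.} Let $\vartheta_r$ be the sum of
$T(z+\one)-T(z)$ over one period of the level $r$. By Lemma~\ref{l:sand} there
are at most $2\vartheta_r$ times $t$ at which some $Z(x,t)$ lies on this level.
By (\ref{e:XT}) and (\ref{e:UW}), $\vartheta_r$ is bounded by a constant times
the sum of $N$ and $4N$ increments of $W$ and $\t W$. The conditioning in
Step~2 costs a factor $O(\sqrt N)$, so the long run average of $\vartheta_r^2$
is $O(N^{5/2})$, which is at most $L^3$.

Since $\tau\ge1$, up to time $t$ the points $Z(x,\cdot)$ visit only levels
$r\le t+{\rm const}$. The levels below $r_0+2N$ are visited at finitely many
times. By the Cauchy--Schwarz inequality, the times at which some $Z(x,t)$ lies
on a bad level have upper frequency at most $L^{-9}L^{3/2}\le1/L$.

\emph{Step 4: the other times are not exceptional.} Let all points $Z(x,t)$ be
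regular. Take an arc of $n$ sites between the bonds $x<x'$, containing $k$
positive particles, $l$ negative ones and $h$ vacancies. Then
\[
 Z(x',t)=Z(x,t)+(-k,l),\qquad Y(x',t)=Y(x,t)+h .
\]
By Lemma~\ref{l:sand}, the increments of $U$ and $\t U$ from $Z(x,t)$ to
$Z(x',t)$ differ from $-h$ and $h$, respectively, by at most $\Lambda$. With
$E=\ep_1n+2\Lambda$, regularity gives
\[
 |c_1k-c_2l-h|\le E,\qquad |c_1l-c_2k-h|\le E .
\]
Subtract and add these two expressions, and use $h=n-k-l$:
\[
 (c_1+c_2)\,|k-l|\le2E,\qquad |(c_1-c_2+2)(k+l)-2n|\le2E .
\]
Take $\ep_1$ small and then $C$ large. By (\ref{e:c12}), for large $L$ and
$n\ge C\log L$ both $k/n$ and $l/n$ are within $\ep$ of $\rho$.
\end{proof}

\begin{remark}
The representation also explains why the coefficient $b$ cannot govern phase
separation. Adding a constant $m$ to all passing times turns a pair of
solutions $(U,\t U)$ on the cylinder into the pair $(U+mr,\t U+mr)$. The
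difference $\t U-U$, which locates the vacancies among the exchanges, does not
change. But $\lambda_n$ becomes $\lambda_n+2m$, so $b$ is multiplied by
$\lambda_\infty/(\lambda_\infty+2m)$.
\end{remark}

\end{document}
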